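\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\err}{\operatorname{err}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\fail}{\textsf{fail}}

\title{Recognizing $k$-leaf powers in polylogarithmic time per edge update}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is a $k$-leaf power when its vertices can be made the leaves of a tree so that its edges are exactly the pairs at distance at most $k$. Lafond proved that these graphs can be recognized in time $n^{f(k)}$. We show that the answer can be maintained while the graph changes. We give a deterministic data structure that supports arbitrary edge insertions and deletions in worst-case time $f(k)\log^4 n$, and reports after each of them whether the current graph is a $k$-leaf power. The graph may move arbitrarily far from the class and later return to it. For every $k\ge3$, time $\Omega(\log n)$ per update is necessary.

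The algorithm keeps coarser and coarser partitions of the vertices into sets of small cut-rank. Each partition can be coarsened by a constant factor in time nearly linear in its number of parts, unless the graph is so far from the class that it cannot return for many updates. The method applies to every monadic second-order property whose models have bounded rank-width.
\end{abstract}

\section{Introduction}

Nishimura, Ragde and Thilikos~\cite{NRT} introduced leaf powers as a model for reconstructing a phylogeny from coarse data. All that is known about two species is whether they are similar, and one looks for a tree in which the similar pairs are precisely the nearby ones. Formally, a \emph{$k$-leaf root} of a graph $G$ is a tree with leaf set $V(G)$ in which two distinct leaves are at distance at most $k$ exactly when they are adjacent in $G$. A graph that has such a tree is a \emph{$k$-leaf power}.

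After two decades of work on small values of $k$, Lafond~\cite{Lafond} proved that $k$-leaf powers can be recognized in time $n^{f(k)}$. His algorithm takes a fixed graph. Similarity data get corrected, however, and one correction can have distant effects: a single new edge may close a long induced cycle, which no leaf power contains. In this paper we show that, for every constant $k$, each correction can be processed in polylogarithmic time.

\subsection{Related work}

Before~\cite{Lafond}, polynomial-time algorithms were known for $k\le6$~\cite{BL,BLS,CK,Ducoffe}. Eppstein and Havvaei~\cite{EH} gave a fixed-parameter algorithm in $k$ and the degeneracy. Dupr\'e la Tour, Lafond and Ndiaye~\cite{DLN} proved that recognition is NP-complete when $k$ is part of the input. Both~\cite{Lafond} and~\cite{DLN} ask whether the exponent of $n$ can be made independent of $k$. For some restricted graph classes, the smallest feasible $k$ can be found in linear time; see Ceban and Rosenke~\cite{CR}. All these algorithms are static.

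Dynamic recognition algorithms for dense classes usually refuse any update that would take the graph out of the class. This is the model of Shamir and Sharan~\cite{SS} for cographs, and of Gioan and Paul~\cite{GP}, whose work covers $3$-leaf powers. For a class closed under edge deletion, the restriction can be lifted by postponing the offending insertions~\cite{EGIS}. Leaf powers are not closed under edge deletion. Indeed, if the edges of a clique are inserted in random order, then the first and last graphs are $2$-leaf powers, while the graphs halfway through have no tree-like structure.

It is known that $k$-leaf powers have bounded clique-width~\cite{GW}, or equivalently bounded rank-width~\cite{OS}. The dynamic result closest to ours is that of Korhonen and Soko{\l}owski~\cite{KS}. They maintain a rank decomposition, and any fixed monadic second-order (MSO) property, in amortized time $n^{o(1)}$ per update, under the promise that the rank-width stays bounded at all times. For treewidth, Korhonen~\cite{Korhonen} obtained amortized time $O(\log n)$.

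\subsection{Our contributions}

\begin{theorem}\label{thm:main}
There are a computable function $f$ and a deterministic data structure with the following properties. Given $k\ge2$ and any graph with $n$ vertices and $m$ edges, it is initialized in time $f(k)\,n\log^2n+O(m\log^2n)$. It then supports arbitrary edge insertions and deletions in worst-case time $f(k)\log^4n$. After initialization and after every update, it reports whether the current graph is a $k$-leaf power.
\end{theorem}

The initialization alone gives Lafond's theorem, with an exponent independent of $k$. Our main contribution is the update bound, for which we make no assumption on the graphs that arise. We derive it from a more general statement.

\begin{theorem}\label{thm:general}
Fix an integer $w\ge1$ and an MSO sentence $\varphi$ on graphs, with quantifiers over vertices and vertex sets. There is a deterministic data structure that is initialized in time $g\,n\log^2n+O(m\log^2n)$ and supports arbitrary edge insertions and deletions in worst-case time $g\log^4n$, where $g$ is computable from $w$ and $\varphi$. At all times it either reports correctly whether the current graph satisfies $\varphi$, or reports correctly that its rank-width exceeds $w$.
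\end{theorem}

For MSO properties, this improves the update time of~\cite{KS} from $n^{o(1)}$ to polylogarithmic, makes it worst-case, and removes the promise. We also observe that $\Omega(\log n)$ time per update is needed for every $k\ge3$ (Proposition~\ref{prop:lower}). We do not close the gap between $\log n$ and $\log^4n$, and our function $f$ is very large.

\subsection{Overview of our algorithm}

We first prove that being a $k$-leaf power is an MSO property. Consequently, a vertex set whose members have few different neighborhoods outside the set can be described by a constant amount of information. The algorithm merges such sets, starting from single vertices, until only a constant number remain. This raises four issues.

\begin{enumerate}
\item \emph{Merging must be safe.} A careless merge could make later merges impossible. We only create so-called titanic sets. In a graph of small rank-width, any partition into $N$ titanic sets allows $\Omega(N)$ further disjoint merges.

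\item \emph{Merges must be found quickly.} The graph between the $N$ parts may be dense, so we cannot afford to read it. We store it in a compressed table. One greedy scan of the table groups the rows into cells of nearly equal rows. The deviations from the cells form a sparse graph, in which merges can be found by local search.

\item \emph{Failure must be informative.} If the search finds too few merges, then $\Omega(N/\log n)$ updates are needed before the graph can be a $k$-leaf power. We can answer ``no'' in the meantime.

\item \emph{Work must be reused.} An update spoils only the $O(\log n)$ merged sets that contain one of its endpoints. A partition with $N$ parts therefore remains useful for $\Omega(N/\log n)$ updates, during which its successor is computed in the background.
\end{enumerate}

\paragraph{Origin of the tools.}
Titanic sets come from Robertson and Seymour~\cite{RS}, and Hlin\v{e}n\'y and Oum~\cite{HO} used them to compute rank decompositions. Splitting a set into boundedly many well-linked sets is central to Korhonen's data structure~\cite{Korhonen}. Shrinking a graph by many disjoint local reductions is the strategy of Bodlaender and Hagerup~\cite{BH} for treewidth. Our tables share equal subtrees as decision diagrams do~\cite{Bryant}. Finding nearly equal rows by their restrictions to a few columns is familiar from range searching~\cite{CW}, and background rebuilding goes back to Overmars and van Leeuwen~\cite{OL}. What we add is a deterministic search for merges that runs on the compressed graph and tolerates wrong edges (Lemmas~\ref{lem:split}, \ref{lem:cells} and~\ref{lem:merge}), and the schedule that exploits this tolerance.

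\section{Preliminary notions}

Graphs are simple and have vertex set $V=\{1,\dots,n\}$. We work on a word RAM with words of $O(\log n)$ bits. To \emph{flip} a pair $uv$ is to insert or delete the edge $uv$. This flip \emph{touches} the sets that contain $u$ or $v$. In a rooted tree the leaves are the nodes without children, and as in~\cite{Lafond} we take leaf roots to be rooted.

\subsection*{Cut-rank and types}

Let $M$ be the adjacency matrix of $G$ over $\F$. The \emph{cut-rank} of $X\subseteq V$ is $\rho(X)=\rk M[X,V\setminus X]$. This function is symmetric and submodular~\cite{OS}, so
\begin{equation}\label{eq:sub}
\rho(X\cup Y)+\rho(X\cap Y)\le\rho(X)+\rho(Y),\qquad
\rho(X\setminus Y)+\rho(Y\setminus X)\le\rho(X)+\rho(Y).
\end{equation}
Two vertices of $X$ are in the same \emph{class of $X$} if they have the same neighbors outside $X$. There are at most $2^{\rho(X)}$ classes. The smallest vertex of each class is a \emph{representative} of $X$.

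A \emph{rank decomposition} is an unrooted tree with leaf set $V$ whose internal nodes have degree three. Each of its edges divides $V$ into two \emph{sides}. The \emph{rank-width} of $G$ is at most $w$ if, in some rank decomposition, every side has cut-rank at most $w$.

Throughout the paper we fix $w\ge 1$ and put $c=4^w$. We call $G$ \emph{$e$-close} if at most $e$ flips turn it into a graph of rank-width at most $w$. The case $e=0$ of the next lemma is known, up to the constant (see~\cite{PP}).

\begin{lemma}\label{lem:traces}
If $G$ is $e$-close and $Z_1,\dots,Z_s\subseteq V$ are nonempty and pairwise disjoint, then
\[
\sum_{i}\bigl|\{N(v)\cap Z_i: v\in V\}\bigr|\le 3c\sum_i|Z_i|+2e .
\]
\end{lemma}

\begin{proof}
A flip changes two entries of $M$, so it increases the left side by at most two. It thus suffices to treat $e=0$ and a single set $Z$. The case $|Z|=1$ is clear. Otherwise, take a rank decomposition of width at most $w$. Its smallest subtree containing $Z$ consists of fewer than $2|Z|$ paths between branching nodes and leaves. Every vertex outside $Z$ hangs from the interior of one of these paths. The vertices hanging from one path form an intersection of two sides, which has cut-rank at most $2w$. Hence they have at most $c$ different neighborhoods in $Z$. The vertices of $Z$ contribute at most $|Z|$ more.
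\end{proof}

Fix an MSO sentence $\varphi$. The \emph{type} of a set $X$ records which MSO sentences, of quantifier rank at most that of $\varphi$, hold in $G[X]$ when each class of $X$ is given a unary predicate. The classes are ordered by their representatives. We use the composition theorem for MSO in the following form~\cite{CMR,Makowsky}. For a bounded number of classes there are finitely many types. If $X$ is the disjoint union of a bounded number of sets $X_i$ with boundedly many classes, then the type of $X$ is a computable function of the types of the $X_i$, the adjacencies between their representatives, and the way these representatives fall into the classes of $X$.

\subsection*{Leaf powers and their properties}

\begin{lemma}[cf.~\cite{GW}]\label{lem:rw}
Every $k$-leaf power has rank-width at most $k$.
\end{lemma}

\begin{proof}
In a $k$-leaf root, replace every node with many children by a binary tree, remove the root as long as it has only one child, and suppress the nodes of degree two. For each edge of the resulting decomposition, some internal node $x$ of the leaf root lies on all paths between the two sides. The neighbors of a vertex on the other side are determined by its distance to $x$, and there are none unless that distance is in $\{1,\dots,k-1\}$.
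\end{proof}

We next describe leaf roots by the depths of their leaves. Once depths are fixed, finding a tree is a problem about ultrametrics, which is solved by bottleneck paths; both ideas are classical in numerical taxonomy~\cite{ABFPT,FKW}. Let $k\ge2$. For $\delta:V\to\mathbb Z$, put
\[
\mu(u,v)=\lceil(\delta(u)+\delta(v)-k)/2\rceil .
\]
A \emph{violation} is a path of $G$ with distinct nonadjacent ends $u,v$ in which every edge $ab$ has $\mu(a,b)\ge\mu(u,v)$. We call $\delta$ \emph{smooth} if $|\delta(u)-\delta(v)|\le k-2$ for every edge $uv$.

\begin{lemma}\label{lem:depth}
A graph is a $k$-leaf power if and only if it has a smooth function $\delta$ with no violation.
\end{lemma}

\begin{proof}
Given a $k$-leaf root, let $\delta$ be the depth. Two distinct leaves $u,v$ are at distance at least $|\delta(u)-\delta(v)|+2$, so $\delta$ is smooth. They are adjacent exactly when their lowest common ancestor has depth at least $\mu(u,v)$. In a violation with ends $u,v$, all vertices would have a common ancestor of depth at least $\mu(u,v)$, making $u$ and $v$ adjacent.

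For the converse, we may assume that $G$ is connected with $n\ge2$, since leaf roots of the components can be joined by long paths. Let $H_\ell$ be the graph on $V$ formed by the edges $ab$ with $\mu(a,b)\ge\ell$, and let $\ell_0$ be the least value of $\mu$ on an edge. Smoothness gives $\mu(u,v)<\delta(v)$ for every edge $uv$, so $v$ is isolated in $H_\ell$ for $\ell\ge\delta(v)$.

Create a node $(\ell,X)$ for every $\ell\ge\ell_0$ and every component $X$ of $H_\ell$ that has a vertex $v$ with $\delta(v)\ge\ell$. For $\ell>\ell_0$, its parent is the node $(\ell-1,X')$ with $X\subseteq X'$. This is a tree whose leaves are exactly the nodes $(\delta(v),\{v\})$. The distance between the leaves $u$ and $v$ is $\delta(u)+\delta(v)-2\ell$, where $\ell$ is the largest integer for which $H_\ell$ connects them. It is at most $k$ exactly when $H_{\mu(u,v)}$ connects them. This holds if $uv$ is an edge. It fails otherwise, because there is no violation.
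\end{proof}

To express this condition in logic we reduce depths modulo a constant, a device also used in~\cite{EH}.

\begin{lemma}\label{lem:mso}
For each $k\ge2$, one can compute an MSO sentence whose models are the $k$-leaf powers.
\end{lemma}

\begin{proof}
We use the following observation. If $x,y,z$ is an induced path and $\delta(y)\ge\max(\delta(x),\delta(z))$, then this path is a violation. In particular, Lemma~\ref{lem:depth} implies that $k$-leaf powers are chordal.

We first claim that if a smooth $\delta$ has a violation, then it has one whose values lie among $2k$ consecutive integers. Take a shortest violation, with ends $u,v$, and put $s=(\delta(u)+\delta(v))/2$. If it has two edges, smoothness gives the claim, so assume it is longer. Each of its edges $ab$ has $\delta(a)+\delta(b)\ge2s-1$. By smoothness all its values are at least $s-(k-1)/2$, and hence both ends have values at most $s+(k-1)/2$. Suppose that the maximum is attained at an interior vertex $y$, with neighbors $x,z$ on the path. By the observation and minimality, $xz$ is an edge. Skipping $y$ does not give a violation, so $\mu(x,z)<\mu(u,v)$. Thus $\min(\delta(x),\delta(z))<s$ and $\delta(y)<s+k-2$. The claim follows.

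The sentence says that $G$ is chordal and has a coloring by the residues modulo $4k$ such that:
\begin{enumerate}[(i)]
\item along each edge, the difference of the colors is congruent to an integer of absolute value at most $k-2$;
\item for each $0\le i<4k$, if $V_i$ is the set of vertices $v$ whose color is congruent to an integer $\delta_i(v)\in[i,i+2k)$, then $\delta_i$ has no violation in $G[V_i]$.
\end{enumerate}
For each pair of colors of the ends, a violation is a path in a subgraph defined by colors. So these conditions, like chordality, are expressible in MSO.

Suppose that a coloring is the reduction of a smooth $\delta$. Along an edge of $G[V_i]$, the differences of $\delta$ and of $\delta_i$ are congruent, and their absolute values are below $k$ and $2k$. They are therefore equal, and $\delta-\delta_i$ is constant on each component of $G[V_i]$. Adding a constant preserves violations. By the claim, (ii) holds exactly when $\delta$ has no violation.

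It remains to see that a coloring of a chordal graph satisfying (i) is the reduction of a smooth function. Give each oriented edge the integer specified by (i). The sum around a triangle is divisible by $4k$ and has absolute value below $3k$, so it is zero. By splitting along chords, the sum around every cycle is zero. Summing along paths from one vertex of each component now defines $\delta$. Lemma~\ref{lem:depth} completes the proof.
\end{proof}

From now on we work towards Theorem~\ref{thm:general}. The $O(\cdot)$ notation hides factors computable from $w$ and $\varphi$. Besides $c=4^w$, we use the constants
\[
\kappa=2^{c^2},\qquad q=3^{c^2},\qquad t=2^cq^2+1,\qquad
\gamma=\frac1{24t^2},\qquad \varepsilon=\frac{\gamma}{8t}.
\]

\section{Finding sets that can be merged safely}

\subsection{Titanic sets}

A set $P\subseteq V$ is \emph{titanic} if, whenever it is partitioned into three possibly empty sets, one of them has cut-rank at least $\rho(P)$. Singletons are titanic in every graph. Note that a flip that does not touch $P$ preserves the classes of $P$, its type, and the cut-ranks of all its subsets. In particular, it preserves the property of being titanic.

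A \emph{titanic partition} is a partition of $V$ into nonempty titanic sets, called \emph{parts}. We say that $X\subseteq V$ \emph{attracts} $P$ if $\rho(Y)\ge\rho(P)$ whenever $P\cap X\subseteq Y\subseteq P$. Supersets of $X$ then attract $P$ as well. By~\eqref{eq:sub},
\begin{equation}\label{eq:move}
\begin{aligned}
\rho(X\cup P)&\le\rho(X)&&\text{if $X$ attracts $P$,}\\
\rho(X\setminus P)&\le\rho(X)&&\text{if $V\setminus X$ attracts $P$.}
\end{aligned}
\end{equation}
The next lemma is a standard uncrossing argument (cf.~\cite{HO,RS}).

\begin{lemma}\label{lem:uncross}
\begin{enumerate}[(a)]
\item If $P$ is titanic and $P\subseteq X_1\cup X_2\cup X_3$, then some $X_i$ attracts $P$.
\item Let $X$ be a union of parts of a titanic partition. If $X$ is not titanic, then it can be partitioned into three possibly empty unions of parts, each of cut-rank less than $\rho(X)$.
\end{enumerate}
\end{lemma}

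\begin{proof}
(a) Otherwise $P$ is the union of three sets $Y_1,Y_2,Y_3$ of cut-rank less than $\rho(P)$. Choose them with minimum total size. If $Y_i$ and $Y_j$ intersect, then by~\eqref{eq:sub} one of $Y_i\setminus Y_j$ and $Y_j\setminus Y_i$ has cut-rank less than $\rho(P)$, contradicting minimality. So the three sets partition $P$, and $P$ is not titanic.

(b) Start with any partition of $X$ into three sets of smaller cut-rank. For each part $P\subseteq X$ in turn, move all of $P$ into one of the three sets that attracts it. By~\eqref{eq:move}, none of the three cut-ranks increases.
\end{proof}

\subsection{Many small sets of low cut-rank}

The first half of the next proof is essentially the fact, used in~\cite{HO}, that contracting titanic sets does not increase the width.

\begin{lemma}\label{lem:many}
Suppose that $G$ has rank-width at most $w$ and has a titanic partition with $N\ge t$ parts. Then there are at least $N/(6t)$ pairwise disjoint sets, each of which is a union of between $t$ and $2t$ parts and has at most $c$ classes.
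\end{lemma}

\begin{proof}
We place the parts on a rank decomposition of width at most $w$. For a part $P$, choose an inclusion-minimal side $X$ that attracts $P$. One exists by Lemma~\ref{lem:uncross}(a). If $V\setminus X$ also attracts $P$, subdivide the corresponding edge and place $P$ on the new node.

Suppose that $V\setminus X$ does not attract $P$. By Lemma~\ref{lem:uncross}(a), $X$ is not the union of two smaller sides, so $X=\{v\}$ for some $v$. Moreover $\rho(P)>0$, since otherwise every set attracts $P$. As $\rho(\emptyset)=0$, this forces $v\in P$. Place $P$ on the leaf $v$.

Now each node carries at most one part. For every edge of the subdivided tree and every part $P$, the side in the direction of $P$ attracts $P$. Fix an edge, and move the parts one at a time entirely to the side on which they were placed. Moving one part does not change how the others are divided. By~\eqref{eq:move}, the union of the parts placed on either side of the edge has cut-rank at most $w$.

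Root the tree at a leaf. Repeatedly detach a minimal rooted subtree of what remains that carries at least $t$ parts. Each such piece carries fewer than $2t$ parts, and fewer than $t$ parts are left over. So the number $p$ of pieces is at least $N/(3t)$. Each piece hangs directly below at most one other, and hence at least $p/2$ pieces have at most one piece directly below them. Such a piece is bounded by at most two edges. By~\eqref{eq:sub}, the union of its parts has cut-rank at most $2w$, and so it has at most $c$ classes.
\end{proof}

\subsection{Splitting a set into titanic sets}

A set with few classes need not be titanic. We could split it by repeated use of Lemma~\ref{lem:uncross}(b), but our data structure cannot evaluate cut-ranks quickly: it can compare two rows of $M$, but it cannot test whether several rows are linearly dependent. The next lemma avoids such tests.

Let $R$ be the set of representatives of the parts of a titanic partition. If $Y$ is a union of parts, then $M[Y,V\setminus Y]$ is obtained from $M[R\cap Y,R\setminus Y]$ by repeating rows and columns. Thus $G[R]$ determines the cut-rank and the classes of $Y$.

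\begin{lemma}\label{lem:split}
Let $U$ be a union of at most $2t$ parts. Suppose that $R\cap U$ is colored with at most $c$ colors, and that vertices of the same color have the same neighbors in $R\setminus U$. From these parts, $G[R\cap U]$ and the coloring, one can compute in constant time a partition of $U$ into at most $q$ titanic unions of parts, each of cut-rank at most $c^2$.
\end{lemma}

\begin{proof}
For a union of parts $Y\subseteq U$, let $\alpha(Y)$ be the rank of $M[R\cap Y,R\cap(U\setminus Y)]$, and let $K(Y)\subseteq\F^{R\cap Y}$ be its left kernel. Adding up the coordinates of each color maps $K(Y)$ onto a subspace $A(Y)\subseteq\F^c$. Put
\[
\Phi(Y)=\alpha(Y)+c\dim A(Y).
\]
This number can be computed from the given data, and $\Phi(U)\le c^2$.

Let $\pi:\F^c\to\F^{R\setminus U}$ be the linear map that sends each color to the common row of its vertices, and unused colors to zero. The algorithm does not know $\pi$. The left kernel of $M[R\cap Y,R\setminus Y]$ is the kernel of the composite map $K(Y)\to A(Y)\to\F^{R\setminus U}$. Therefore
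\[
\rho(Y)=\alpha(Y)+\dim\pi(A(Y))\le\Phi(Y).
\]
We claim that if $Y'\subseteq Y$ are unions of parts and $\rho(Y')<\rho(Y)$, then $\Phi(Y')<\Phi(Y)$. Extension by zeros embeds $K(Y')$ in $K(Y)$, so $A(Y')\subseteq A(Y)$. If these spaces are equal, the formula gives $\alpha(Y')<\alpha(Y)$. Otherwise the dimension drops by at least one, while $\alpha(Y')\le\rho(Y')<\rho(Y)\le\alpha(Y)+c$. The claim holds in both cases.

Start with $U$. As long as some current set can be partitioned into three possibly empty unions of parts that all have smaller $\Phi$, replace it by the nonempty ones. This ends with at most $3^{c^2}=q$ sets, each with $\rho\le\Phi\le c^2$. They are titanic by Lemma~\ref{lem:uncross}(b) and the claim.
\end{proof}

\section{Computing a coarser partition}

\subsection{Tables}

A \emph{table} for a $0/1$ matrix is built on an ordered binary tree whose leaves are the columns. The \emph{trace} of a row at a node is its restriction to the columns below that node. At every node, the symbols $\mathbf 0$ and $\mathbf 1$ denote the two constant traces. Every other trace that occurs at a node is stored exactly once, as the pair of its traces at the two children. These pairs are kept in a balanced search tree, with reference counters. Each row points to its trace at the root. Thus two traces at the same node can be compared in constant time.

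The \emph{height} of a table is that of its binary tree. Its \emph{size} is the total number of rows, columns and stored traces. A table for $G[R]$ is a table for $M[R,R]$. All our tables have height $O(\log n)$, and support the following operations.

\begin{itemize}
\item \emph{Read an entry}, in time $O(\log n)$, by following the path to its column.
\item \emph{Change an entry}, in time $O(\log^2n)$. Look up or create the new traces of the row along that path, from the bottom up, and remove the old ones that are no longer used. The size grows by $O(\log n)$.
\item \emph{Duplicate a row or a column}, in time $O(\log n)$. For a row, copy its pointer. For a column, give its leaf two children. All traces at the former leaf are constant, so no stored trace changes.
\item \emph{Find the next column on which two rows differ}, after a given position, in time $O(\log n)$. The later columns are those below the right children hanging off one path. Find the first of these nodes at which the traces differ, and descend from it.
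\end{itemize}

We also need to shrink a table when representatives disappear.

\begin{lemma}\label{lem:restrict}
Suppose we have a table for $G[R]$ of size $S$ and height $O(\log n)$, a nonempty set $R'\subseteq R$, and a bound $B\ge|R'|$. In time $O(S\log n+B\log^2n)$ one can either report failure, or build a table for $G[R']$ of height at most $\lceil\log_2n\rceil$ with at most $B$ stored traces at each depth. There is no failure if $G$ is $e$-close and $B\ge3c|R'|+2e$.
\end{lemma}

\begin{proof}
At each node of the old table, number the traces, including $\mathbf 0$ and $\mathbf 1$, so that two of them get the same number exactly when they agree on the columns in $R'$. This takes time $O(S\log n)$, by sorting pairs from the bottom up.

Build a balanced binary tree on the columns $R'$, in their old order. The columns below a new node are the members of $R'$ below $O(\log n)$ old nodes, all on or next to two paths from the old root. Hence the trace of a row at the new node is identified by a string of $O(\log n)$ numbers, which can be read in time $O(\log n)$.

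Process the new tree one depth at a time, keeping one witness row for each distinct trace. At the root, use all rows in $R'$. To pass to the next depth, compute the strings of each witness at both children of its node, prefixed by the number of the child. Radix sort then identifies the distinct traces and the pairs to be stored. Report failure if some depth has more than $B$ traces. Each depth takes time $O(S+B\log n)$. Finally, replace constant traces by their symbols and build the search trees.

The nodes at one depth have disjoint column sets, so the last assertion follows from Lemma~\ref{lem:traces}.
\end{proof}

\subsection{Cells of nearly equal rows}

\begin{lemma}\label{lem:cells}
Let $b\ge1$ be a constant and put $D=6cb$. From a table for $G[R]$ of height $O(\log n)$, one can compute in time $O(|R|\log^2n)$ a set $Z\subseteq R$, a partition of $R$ into \emph{cells}, and sets $\err(x)\subseteq R$ for $x\in R$, such that:
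\begin{enumerate}[(a)]
\item two rows are in the same cell if and only if they agree on $Z$;
\item two rows $x,x'$ in the same cell differ exactly on the columns of $\err(x)\mathbin\triangle\err(x')$;
\item $\sum_{x\in R}|\err(x)|\le D|R|$;
\item if $G$ is $e$-close, then $|Z|\le2|R|/b+e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with one cell and with $Z$ and all sets $\err(x)$ empty, and scan the columns in order. The current column $y$ divides each cell into the rows with entry $0$ and those with entry $1$. Call the smaller of these two sets, which may be empty, the \emph{minority} of the cell; break ties arbitrarily. If the minorities have at least $D$ rows in total, add $y$ to $Z$ and make each nonempty minority a new cell. Otherwise, add $y$ to $\err(x)$ for every row $x$ in a minority.

Properties (a) and (c) are immediate. Two rows that end in the same cell were together when each column was scanned, which gives (b).

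For (d), assume $Z\neq\emptyset$. Let $Z_1$ consist of the columns of $Z$ that split at least $6c$ cells, and let $Z_2=Z\setminus Z_1$. By (a) and Lemma~\ref{lem:traces}, there are at most $3c|Z|+2e$ final cells. Hence $6c|Z_1|\le3c|Z|+2e$, which gives $|Z_1|\le|Z_2|+e$. Each column of $Z_2$ splits some cell into two sets of at least $b$ rows each. In the binary tree of all splits, the cells with at least $b$ rows form a subtree with at most $|R|/b$ leaves. So there are at most $|R|/b$ such splits, and (d) follows.

To implement the scan, keep each cell as a linked list sorted by row number, and let each row know its cell. For each pair of consecutive rows of a cell, store in a search tree the next unscanned column on which they differ. At column $y$ we extract the consecutive pairs that differ there, and sort them by cell and row number. A cell whose minority has $s$ rows has at most $2s$ such pairs. They cut its list into runs with alternating entries. Walking through the odd runs and the even runs in parallel finds the minority in $O(s)$ steps. Whether or not we split the cell, only $O(s)$ pairs then need a new query to the table.

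Apart from $O(\log n)$ time per column, we thus spend $O(\log n)$ time for each occurrence of a row in a minority. There are at most $D|R|$ occurrences at columns outside $Z$. At a column in $Z$, the cell of a minority row at least halves, so there are at most $|R|\log_2|R|$ such occurrences.
\end{proof}

\subsection{Merging the parts}

\begin{definition}\label{def:summary}
A \emph{summary} of $G$ consists of the following.
\begin{enumerate}[(S1)]
\item A rooted forest with leaf set $V$. We identify each node with the set of leaves below it. Every node is titanic, has cut-rank at most $c^2$, and has at most $2t$ children. The roots are called \emph{parts}.
\item For each node, its type and its at most $\kappa$ representatives. For each internal node $Y$, also the adjacencies between the representatives of its children, and the class of $Y$ that contains each of them.
\item A table of height $O(\log n)$ for $G[R]$, where $R$ is the set of representatives of the parts.
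\end{enumerate}
\end{definition}

Each class of an internal node is a union of classes of its children. Hence each of its representatives is a representative of a child.

\begin{lemma}\label{lem:merge}
Consider a summary of $G$ with $N\ge t$ parts, whose forest has height at most $L$, where $L\ge1$. In time $O(N\log^2n)$ one can add new roots above some disjoint sets of parts, so that (S1) and (S2) still hold. If $G$ is $(2\varepsilon N/L)$-close, the new forest has at most $(1-\gamma)N$ roots.
\end{lemma}

\begin{proof}
\emph{The algorithm.} Apply Lemma~\ref{lem:cells} with $b=72\kappa t$, noting that $|R|\le\kappa N$. An \emph{error} is a pair $(x,y)$ with $y\in\err(x)$. Let $J$ be the graph on the parts in which two parts are adjacent if some error has an end in each. Call a part \emph{busy} if more than $72\kappa tD$ errors have an end in it. By Lemma~\ref{lem:cells}(c), at most $N/(36t)$ parts are busy.

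For a union of parts $Y$, define its \emph{signature} to be the set
\[
\sig(Y)=\bigl\{(\text{the cell of }x,\ \err(x)\setminus Y): x\in R\cap Y\bigr\}.
\]
A \emph{candidate} is a union $Y$ of at most $2t$ non-busy parts that induce a connected subgraph of $J$, such that $|\sig(Y)|\le c$. Non-busy parts have bounded degree and bounded error sets. So there are $O(N)$ candidates, and we can list them and sort them by signature in time $O(N\log n)$.

We form pairwise disjoint \emph{groups} in two passes.
\begin{enumerate}
\item Go through the candidates with more than $q$ parts. Make each one a group if it is disjoint from the groups formed so far.
\item For each signature, start with an empty \emph{pool} and go through the candidates with that signature and at most $q$ parts. Add a candidate to the pool if it is disjoint from the pool and from all groups. Whenever the pool has more than $q$ parts, make it a group and start a new pool. Discard the last pool of each signature.
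\end{enumerate}
A group $U$ has more than $q$ and at most $2t$ parts. It is a disjoint union of candidates with one signature. Color each $x\in R\cap U$ by the pair that it contributes to the signature of its candidate. Vertices of the same color lie in the same cell and have the same set $\err(x)\setminus U$. By Lemma~\ref{lem:cells}(b), they agree on $R\setminus U$. Lemma~\ref{lem:split} therefore divides $U$ into at most $q$ titanic sets. Create a root for each of them that has at least two parts. In this way every group lowers the number of roots by at least one.

For a new root $Y$, we can test whether two representatives of its children agree on $R\setminus Y$ by listing their differences until one falls outside $Y$ or none is left. This takes $O(1)$ queries and gives the classes of $Y$. The adjacencies in (S2) are read from the table, and the type of $Y$ follows by composition. None of this assumes anything about the rank-width of $G$.

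\medskip\noindent
\emph{Many clean sets.} Now suppose that $e\le2\varepsilon N/L$ flips turn $G$ into a graph $G^*$ of rank-width at most $w$. For the analysis only, delete from the original forest the at most $2eL$ internal nodes touched by these flips. The remaining roots are singletons or untouched, so they form a titanic partition of $G^*$. There are at least $N$ of them, and all but at most $4teL+2e\le6teL$ are untouched parts of the summary.

Apply Lemma~\ref{lem:many} to this partition of $G^*$. Call one of the resulting disjoint sets \emph{clean} if it is a union of untouched, non-busy parts of the summary and is disjoint from $Z$. By Lemma~\ref{lem:cells}(d), the number of sets that are not clean is at most
\[
6teL+\frac N{36t}+\Bigl(\frac N{36t}+e\Bigr)\le\frac N{12t},
\]
since $7teL\le14t\varepsilon N\le N/(36t)$. Thus at least $N/(12t)$ sets are clean. Being untouched, each of them has at most $c$ classes in $G$ as well.

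\medskip\noindent
\emph{Every clean set meets a group.} Let $X$ be clean. Two vertices of $R$ in the same class of $X$ agree on $R\setminus X$, which contains $Z$. By Lemma~\ref{lem:cells}(a) and (b), they contribute the same pair to $\sig(X)$. Hence $|\sig(X)|\le c$. If $Y$ is a component of the subgraph of $J$ induced by the parts of $X$, then $\err(x)\setminus Y=\err(x)\setminus X$ for all $x\in R\cap Y$. So $\sig(Y)\subseteq\sig(X)$, and $Y$ is a candidate.

Suppose that $X$ meets no group. By the first pass, each component has at most $q$ parts. There are then at least $t/q>2^cq$ components, and more than $q$ of them have the same signature. In the second pass, each of these either met the current pool or was added to it. That pool never became a group, so it was the last pool of this signature. But the last pool has at most $q$ parts and cannot meet more than $q$ disjoint components. This is a contradiction.

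A group meets at most $2t$ clean sets. There are therefore at least $N/(24t^2)=\gamma N$ groups.
\end{proof}

\section{Putting it all together}

We may assume that $n$ exceeds any fixed constant. Put $N_j=(1-\gamma/2)^jn$, and let $L$ be the least integer with $N_L<2t$. Then $L=\Theta(\log n)$. Let $G_\tau$ be the graph after $\tau$ updates.

A \emph{snapshot of level $j$ and time $\tau$} is either the symbol \fail{} or a summary of $G_\tau$ such that:
\begin{itemize}
\item the forest has at most $N_j$ roots and height at most $j$;
\item the table has height at most $\lceil\log_2n\rceil$, and at most $B_j=(3c\kappa+2)N_j$ stored traces at each depth.
\end{itemize}
A snapshot of level $j+1$ is built from one of level $j$, called its \emph{base}. We cannot afford to copy a forest. Its nodes are therefore never modified, point only to their children, and are shared between snapshots.

\begin{lemma}\label{lem:step}
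Let $j<L$ and $0\le\tau-\sigma\le\varepsilon N_j/L$. Suppose we have a snapshot of level $j$ and time $\sigma$, obtained from a snapshot of level $0$ by $j$ applications of this lemma, together with the updates between $\sigma$ and $\tau$. Then a snapshot of level $j+1$ and time $\tau$ can be computed in time $O(N_j\log^2n)$, without modifying the base. If the base is not \fail{} and $G_\tau$ is $(\varepsilon N_j/L)$-close, then the result is not \fail.
\end{lemma}

\begin{proof}
If the base is \fail, return \fail. Otherwise, copy its table and its list of parts, and perform three steps.

\medskip\noindent
\emph{Step 1: replay the updates.} List the internal nodes touched by the updates; we explain how at the end. There are at most $2L(\tau-\sigma)\le2\varepsilon N_j$ of them. Dissolve them from the top down, still in the graph $G_\sigma$, as follows. To dissolve a root $Y$, replace it by its children in the list of parts. For each new representative, duplicate the row and column of the representative of its class in $Y$. All entries that involve a vertex outside $Y$ are then correct. Overwrite the $O(1)$ entries inside $Y$ with the values stored in (S2).

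Each dissolution increases the depths of the columns in $Y$ by $O(1)$ and leaves the other columns alone. As the forest has height at most $L$, the table keeps height $O(\log n)$.

Every endpoint of an update is now a singleton part. Apply the updates to the table. All remaining internal nodes are untouched, so we have a summary of $G_\tau$. It has $N\le(1+4t\varepsilon)N_j=(1+\gamma/2)N_j$ parts, and its table has size $O(N_j\log n)$.

\medskip\noindent
\emph{Step 2: merge.} If $N\le N_{j+1}$, do nothing. Otherwise $N\ge N_j/2\ge t$, and we apply Lemma~\ref{lem:merge}. Return \fail{} if more than $N_{j+1}$ roots remain. If $G_\tau$ is $(\varepsilon N_j/L)$-close, then it is $(2\varepsilon N/L)$-close, and the number of roots is at most $(1-\gamma)(1+\gamma/2)N_j\le N_{j+1}$.

\medskip\noindent
\emph{Step 3: shrink the table.} Apply Lemma~\ref{lem:restrict} with $B=B_{j+1}$ to the set $R'$ of representatives of the current roots, and return \fail{} if it fails. We have $|R'|\le\kappa N_{j+1}$ and $\varepsilon N_j/L\le N_{j+1}$. So this step succeeds if $G_\tau$ is $(\varepsilon N_j/L)$-close.

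\medskip
Each step takes time $O(N_j\log^2n)$, provided that we can list the touched nodes. For that purpose, the new snapshot keeps a pointer to its base, and a search tree that maps each of the $N$ parts present after Step~1 to its new parent, if any. To list the ancestors of a vertex in a snapshot, first list them recursively in its base, counting the leaf itself. Exactly one node of that list is a key of the search tree. Cut the list after that node and append its new parent, if there is one. This takes time $O(L^2\log n)$ per vertex. For the $O(N_j/L)$ endpoints of the updates, the total is $O(N_j\log^2n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Give level $j$ the \emph{period} $p_j=\lfloor\varepsilon\gamma N_j/(4L)\rfloor$. Then $p_0\ge1$ for large $n$, and $p_L=0$. Summing a geometric series gives
\begin{equation}\label{eq:age}
2\sum_{i\ge j}p_i\le\varepsilon N_j/L .
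\end{equation}

\noindent
\emph{The schedule.} During initialization we build a balanced \emph{master table} for $G_0$, by changing $2m$ entries of the zero matrix. A snapshot of level $0$ consists of the forest of singletons and a copy of the master table. If that table has more than $B_0$ stored traces at some depth, the snapshot is \fail{} instead; we keep one counter per depth to test this. We compute snapshots of time $0$ at all levels, using Lemma~\ref{lem:step}.

Suppose $p_j\ge1$. At every positive multiple $\tau$ of $p_j$ we start a job that computes a snapshot of level $j$ and time $\tau$. Its work is spread evenly over the next $p_j$ updates. For $j=0$, the job applies the updates $\tau-p_0+1,\dots,\tau$ to the master table and then forms the snapshot. For $j\ge1$, it applies Lemma~\ref{lem:step} to the latest snapshot of level $j-1$ that was complete when the job started.

For the levels with $p_j=0$, we compute a snapshot of the current time after every update. We do so in increasing order of $j$, again from the latest complete snapshot of level $j-1$.

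Whenever a snapshot of level $j$ is chosen as a base, it is at most $2p_j$ updates old. By~\eqref{eq:age}, Lemma~\ref{lem:step} is applicable.

If the current snapshot of level $L$ is \fail, we report that the rank-width exceeds $w$. Otherwise it has fewer than $2t$ parts. We then compute the type of $V$ by composition and report whether $\varphi$ holds.

\medskip\noindent
\emph{Correctness.} A snapshot other than \fail{} is always a valid summary, so every answer about $\varphi$ is correct. Suppose that $G_\tau$ has rank-width at most $w$. Follow the bases down from the snapshot of level $L$ and time $\tau$, and let $\tau_j$ be the time of the snapshot of level $j$ on this chain. We have $\tau_L=\tau$ and $0\le\tau_{j+1}-\tau_j\le2p_j$. By~\eqref{eq:age}, $\tau-\tau_j\le\varepsilon N_j/L$. Hence both $G_{\tau_j}$ and $G_{\tau_{j+1}}$ are $(\varepsilon N_j/L)$-close for every $j<L$. By Lemma~\ref{lem:traces}, the snapshot of level $0$ on the chain is not \fail. By Lemma~\ref{lem:step} and induction, neither is any other.

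\medskip\noindent
\emph{Complexity.} Building the master table takes time $O(n+m\log^2n)$, with an absolute constant. The initial snapshots take time $\sum_jO(N_j\log^2n)=O(n\log^2n)$.

A job of level $j$ takes time $O(N_j\log^2n)$ and is spread over $p_j=\Omega(N_j/L)$ updates. It thus costs $O(\log^3n)$ per update, and all jobs together cost $O(\log^4n)$. The levels with $p_j=0$ have geometrically decreasing sizes $N_j=O(L)$, so together they cost $O(\log^3n)$ per update.

Finally, a snapshot of level $j$ and time $\sigma$ is never accessed after time $\sigma+2\sum_{i\ge j}p_i=\sigma+O(p_j)$, even through a chain of bases. Each level can therefore reuse a constant number of memory buffers in rotation, and only the last $O(p_0)$ updates need to be stored. Memory stays polynomial in $n$, and the bounds hold for update sequences of any length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
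Apply Theorem~\ref{thm:general} with $w=k$ and the sentence of Lemma~\ref{lem:mso}. If the data structure reports that the rank-width exceeds $k$, the graph is not a $k$-leaf power by Lemma~\ref{lem:rw}. Otherwise it reports the answer directly. The whole construction is effective in $k$.
\end{proof}

We end with the lower bound.

\begin{proposition}\label{prop:lower}
For every fixed $k\ge3$, maintaining whether a graph is a $k$-leaf power requires amortized time $\Omega(\log n)$ per update in the cell-probe model with words of $O(\log n)$ bits.
\end{proposition}

\begin{proof}
P\u{a}tra\c{s}cu and Demaine~\cite{PD} proved this bound for maintaining a forest under edge insertions, edge deletions and connectivity queries. Every forest is a $k$-leaf power: in each tree, replace every edge by a path of length $k-2$ and attach a leaf to every original vertex.

Keep two extra adjacent vertices $a,b$. To test whether distinct vertices $u,v$ are connected, insert $ua$ and $vb$, read the answer, and delete both edges again. If $u$ and $v$ were not connected, the graph is a forest. If they were, it has an induced cycle of length at least four and is not a $k$-leaf power.
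\end{proof}

\section{Conclusion}

For every constant $k$, membership in the class of $k$-leaf powers can be maintained in polylogarithmic time under arbitrary edge updates. We leave three questions open.

\begin{itemize}
\item Can the update time be reduced to $f(k)\log n$? Two of our four logarithmic factors come from the number of levels and the height of the forest. The other two come from the tables and the search for merges.

\item How small can $f$ be? The composition theorem hides a tower of exponentials. A dynamic program written directly for Lemma~\ref{lem:depth} would not remove all of this cost, since the search for merges also has large constants.

\item Can a $k$-leaf root be maintained implicitly, with distance queries between leaves answered in polylogarithmic time? When there is no root, can a minimal forbidden induced subgraph be reported in time nearly linear in its size?
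\end{itemize}

\end{document}
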